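\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{thm}{{\sc Theorem}}
\newtheorem{cor}{{\sc Corollary}}
\newtheorem{lem}{{\sc Lemma}}

\newcommand{\qed}{\hspace*{\fill} Q.E.D.}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Lg}{{\mathfrak g}}
\newcommand{\Lk}{{\mathfrak k}}
\newcommand{\Lt}{{\mathfrak t}}
\newcommand{\AJ}{{\rm AJ}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\head}[1]{\medskip\noindent{\sc #1. \quad}}

\title{Abel's theorem for the singular fibres\\
       of a fibre space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

This note determines, up to chains of rational curves, all the fibres
of an equidimensional minimal fibre space of abelian varieties.

For a connected complex projective variety $Y$, possibly reducible, put
$$
 J(Y)=(F^1H^1(Y,\C))^*/H_1(Y,\Z),
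$$
where $F^{\bullet}$ is Deligne's Hodge filtration. The map
$F^1H^1(Y,\{x,y\})\to F^1H^1(Y)$ is bijective, so a path from $x$ to
$y$ defines an element $\AJ(x,y)\in J(Y)$. This construction is
additive and functorial. For smooth $Y$ it is the integration of
holomorphic one forms. In particular $\AJ(x,y)=0$ if a chain of rational
curves joins $x$ to $y$. We say that {\it Abel's theorem holds for} $Y$
if the converse is true and $y\mapsto\AJ(x,y)$ maps $Y$ onto $J(Y)$.

\begin{thm}
 Let $f:X\to B$ be a projective surjective morphism of normal complex
 quasi-projective varieties. Assume that $X$ is klt, that a multiple of
 $K_X$ is pulled back from $B$, that a general fibre is an abelian variety
 of dimension $g$, and that all fibres have dimension $g$.

 Then for every $b\in B$ there are a normal variety $B'$, a dominant
 quasi-finite morphism $B'\to B$ and a point $b'$ over $b$ such that
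 \begin{enumerate}
  \item the normalization $X'$ of the main component of $X\times_BB'$
        is \'etale in codimension one over $X$;
  \item Abel's theorem holds for the fibre $X'_{b'}$.
 \end{enumerate}
 If $B$ is smooth and $f$ has no multiple fibre in codimension one,
 one can take $B'=B$.
\end{thm}

The last condition means that, for every prime divisor of $B$, the
multiplicities of the components of its pull-back have greatest common
divisor one.

\begin{cor}
 If $X$ is smooth, every fibre of $f$ with finite fundamental group is
 rationally chain connected.
\end{cor}

\begin{cor}
 Let $f:X\to B$ be a Lagrangian fibration of a projective irreducible
 symplectic manifold of dimension $2n$ over a normal projective base.
 Then Abel's theorem holds for every fibre $X_b$. If
 $q=\dim F^1H^1(X_b)$, each point of $X_b$ lies on a subvariety of $X_b$
 of dimension $n-q$ whose points are all rationally equivalent.
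\end{cor}

\head{Remark}
For elliptic surfaces the theorem can be read off from Kodaira's list
\cite{kodaira}. Matsushita proved that a fibre space of a projective
irreducible symplectic manifold is Lagrangian \cite{m1} and
equidimensional \cite{m2}. The fibres over general points of the
discriminant are described by Matsushita \cite{m3} and Hwang--Oguiso
\cite{ho}, and by Kim \cite{kim} for a wider class of minimal abelian
fibrations. De Cataldo, Kim and Schnell \cite{dks} let a commutative
group act on every fibre of a Lagrangian fibration. Its affine part
produces rational curves, but it may act trivially on a whole component.
The theorem applies in every codimension and uses no symplectic form.

\head{Remark}
The group $J(Y)$ need not be Hausdorff. This happens for the fibres
with infinite chains of rational curves in \cite{ho}. Let $A$ be an
abelian surface. The family $(A\times\C)/\pm1\to\C/\pm1$ shows that
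$B'$ is needed. Its resolution has a simply connected fibre containing a
$K3$ surface, which shows that the assumption on $K_X$ is needed.

\head{Remark}
We do not treat fibres of dimension greater than $g$, and we do not
decide which values of $q$ occur. If $q=n-j$ along a subvariety of
codimension $j$ in $B$, Corollary 2 shows that its preimage is a
subvariety of the kind conjectured by Voisin \cite{voisin}. The
existence of such strata is not proved here. The Lagrangian case of her
conjecture is due to Lin \cite{lin} for fibred $X$.

\head{Remark}
The rational curves in the proof come from Hacon--McKernan \cite{hm}
and Koll\'ar--Larsen \cite{kl}. The foliation in Step 4 is the quotient
of Campana and Koll\'ar--Miyaoka--Mori \cite[IV.4]{kollar}. The
inequality in Step 7 is a form of the relation between the base change
conductor and the log canonical threshold, for which see
\cite{edixhoven} and \cite{hn}.

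\vspace{5mm}

\noindent
{\sc Proof of Theorem. \quad}
Two points of $X$ are called {\it equivalent} if they are equal or are
joined by a chain of rational curves in one fibre of $f$. We call an
equivalence relation on a variety {\it admissible} if its graph is a
countable union of Zariski closed sets. Our relation is admissible,
because the spaces of stable maps of genus zero to the fibres are proper
over $B$. We use repeatedly that an irreducible variety, or a disc, which
maps into such a union maps into one of its members.

We shall show that the equivalence classes in $X_b$ are parametrized by
a quotient of each semiabelian limit of the smooth fibres. The periods of
this quotient turn out to be independent of the limit and invariant under
the local monodromy. Hence they come from $H^1(X_b)$.

\head{Step 1}
Shrinking $B$, we assume $lK_X\sim0$. Let $B^\circ\subset B$ be a
smooth dense open set over which $f$ is a smooth family of abelian
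varieties. Let $U$ be a small conic neighbourhood of $b$. Then
$X_U=f^{-1}(U)$ retracts onto $X_b$, and $U^\circ=U\cap B^\circ$ is
connected. Put $\pi=\pi_1(U^\circ,t)$.

A {\it meridian} is the image in $\pi$ of a loop in $f^{-1}(U^\circ)$
which goes once around a prime divisor $F$ of $X_U$ lying over
$U\setminus U^\circ$. Since $f$ is equidimensional, $f(F)$ is a divisor.
Thus a meridian has the form $\gamma^m$, where $\gamma$ goes once around
$f(F)$ and $m$ is the multiplicity of $F$. Let $\Gamma$ be the quotient
of $\pi$ by the subgroup generated by all meridians. It does not change
when $B^\circ$ is shrunk, and it is a quotient of
$\pi_1(X_U^{\rm reg})$.

The group $\Gamma$ is finite. Indeed, $g$ general hypersurfaces through
a point $x\in X_b$ cut out a germ which is finite over $(B,b)$. Hence,
for a small neighbourhood $N$ of $x$, the image of $\pi_1(N^{\rm reg})$
has finite index in $\Gamma$. This image is finite, because
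$\pi_1(N^{\rm reg})$ is finite for a klt singularity \cite{braun}.

By the Riemann existence theorem, the $\Gamma$-cover of $U^\circ$ is
induced by a finite normal cover $B'$ of an \'etale neighbourhood of $b$.
The meridians lift, so $X'\to X$ is \'etale in codimension one near
$X'_{b'}$. Hence $X'\to B'$ satisfies our assumptions near $b'$.
Replacing $f$ by it, we may assume
$$
 \pi \mbox{ is generated by meridians.} \leqno{(*)}
$$
If $B$ is smooth, $\pi$ is generated by the loops $\gamma$. If in
addition there is no multiple fibre in codimension one, $(*)$ holds from
the start. So it is enough to prove Abel's theorem for $X_b$ under $(*)$.

Since $X$ is normal, $\pi_1(f^{-1}(U^\circ))\to\pi_1(X_U)$ is
surjective. It kills the loops around divisors. Therefore $(*)$ implies
\begin{equation}\label{onto}
 H_1(X_t,\Z)\longrightarrow H_1(X_U,\Z)=H_1(X_b,\Z)
 \quad\mbox{is surjective.}
\end{equation}

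\head{Step 2}
We use the following results of \cite[\S1]{hm}. If $P$ is klt and
$P'\to P$ is projective and birational, then the fibres are rationally
chain connected, and every curve in $P$ is the birational image of a
curve in $P'$.

Apply this to the graph of a rational map $\psi:P\dashrightarrow X$
over $B$. The total image of a point $a\in P$ lies in one equivalence
class, which we denote by $[\psi](a)$. The function $[\psi]$ is constant
on every rational curve in a fibre of $P\to B$. It can be computed by
taking the limit of $\psi$ along any arc through $a$ which is not
contained in the indeterminacy locus. So it is compatible with
restriction and composition.

The generic fibre of $f$ is a torsor of finite order under an abelian
variety $A$. Choose $k>1$ congruent to $1$ modulo this order. There is
a rational map $\mu:X\dashrightarrow X$ over $B$ with
$\mu(a+x)=ka+\mu(x)$. It has a fixed point $o$ over a finite extension
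of $\C(B)$. By Gabber's lemma \cite{deligne}, an abelian scheme extends
to a semiabelian scheme after a proper surjective base change.
Resolving singularities and shrinking $B^\circ$, we obtain:
\begin{itemize}
 \item a smooth variety $Z$ and a projective surjection $\nu:Z\to B$,
       finite \'etale over $B^\circ$, such that $o$ is defined over
       $\nu^{-1}(B^\circ)$;
 \item a simple normal crossing divisor $D=Z\setminus\nu^{-1}(B^\circ)$,
       such that $E=\nu^{-1}(b)$ is a union of components of $D$;
 \item a semiabelian scheme $G\to Z$ extending $A$.
\end{itemize}
Let $T_v\subset G_v$ be the maximal torus, and $\Lt_v\subset\Lg_v$ the
Lie algebras. Define $\varphi:G\dashrightarrow X$ by $\varphi(a)=a+o$,
and put $c=[\varphi]$. We write $c_v$ for the restriction of $c$ to
$G_v$, and also for its composite with $\exp:\Lg_v\to G_v$.

The function $c_v$ is constant on the cosets of $T_v$. The relation
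$c(a)=c(a')$ is admissible, because the graph of $\varphi$ is proper
over $G$. It stays admissible on the quotient by a connected subgroup on
whose cosets $c$ is constant: for each closed member of the relation,
take the pairs of cosets contained in it. Finally, since
$\varphi(ka)=\mu(\varphi(a))$, we have
\begin{equation}\label{mult}
 c(a)=c(a')\ \Longrightarrow\ c(ka)=c(ka').
\end{equation}

\head{Step 3}
We recall the periods of a semiabelian scheme \cite{fc}. Let $v\in Z$.
Take a polydisc around $v$ with algebraic local coordinates $z_j$ in which
$D=\{z_1\cdots z_e=0\}$. Let $\Lambda$ be the first homology of a nearby
smooth fibre. The monodromy around $z_j=0$ is $1+N_j$, with $N_iN_j=0$.
As a multivalued section of $\Lg$, an element $y\in\Lambda$ has the form
\begin{equation}\label{period}
 y(z)=h_y(z)+\sum_{j=1}^e\frac{\log z_j}{2\pi i}\,(N_jy)(z),
\end{equation}
where $h_y$ and $N_jy$ are holomorphic. The invariant elements of
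$\Lambda$ specialize to $H_1(G_v,\Z)$, and the images of the $N_j$
generate a subgroup of finite index in $H_1(T_v,\Z)$. We define
$$
 p_v:\Lambda\longrightarrow\Lg_v/\Lt_v,\qquad p_v(y)=h_y(v).
$$

Let $(C,0)\to(Z,v)$ be a smooth curve which does not map into $D$, with
local coordinate $t$. Let $s$ be a rational section of $G_C$, and put
$\varphi_s(a)=\varphi(a+s)$. As $G_C$ is the identity component of the
N\'eron model, a multiple of $s$ is regular at $0$. Hence by
(\ref{period}), after a ramified cover of $C$, any given branch of
$\log s$ has the form
$$
 h(t)+\frac{\log t}{2\pi i}\,\lambda(t),
 \qquad h \mbox{ holomorphic},\quad \lambda\in\sum_jN_j\Lambda .
$$

\begin{lem}\label{shift}
 We have $[\varphi_s](\exp\xi)=c_v(\xi+h(0))$ for all $\xi\in\Lg_v$.
\end{lem}

\noindent{\sc Proof. \quad}
Extend $\xi$ to a holomorphic section of $\Lg$ over $C$ near $0$. On the
domain $\{|t_1t_2|<\epsilon\}\subset\C^2$, put $t=t_1t_2$ and
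$$
 \psi(t_1,t_2)
 =\varphi\Bigl(\exp\bigl(\xi+h+\frac{\log t_1}{2\pi i}\lambda\bigr)\Bigr)
 =\varphi_s\Bigl(\exp\bigl(\xi-\frac{\log t_2}{2\pi i}\lambda\bigr)\Bigr).
$$
This is single valued because $\lambda$ is a period. The first
expression is meromorphic where $t_1\ne0$, and the second where
$t_2\neq0$. By Levi's extension theorem, $\psi$ is meromorphic at the
origin too.

Since $\lambda(0)\in\Lt_v$, the punctured $t_1$-axis is sent into the
class $c_v(\xi+h(0))$, and the punctured $t_2$-axis into
$[\varphi_s](\exp\xi)$. By admissibility the two limits at the origin
lie in the same respective classes. Resolve $\psi$ at the origin by
blowing up points. The exceptional curves give a rational chain joining
these limits. \qed

\medskip
Taking $s=0$ and $\log s=y$, we get
\begin{equation}\label{periodic}
 c_v(\xi+p_v(y))=c_v(\xi)\qquad(y\in\Lambda).
\end{equation}
An equidimensional morphism to a normal variety is universally open, by
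Chevalley's theorem. Hence every point of $X_{\nu(v)}$ is the limit of
a section of $X\times_BC$, after a finite cover of $C$.
Lemma \ref{shift} therefore also gives
\begin{equation}\label{surj}
 c_v \mbox{ takes every class in } X_{\nu(v)} \mbox{ as a value.}
\end{equation}

\head{Step 4}
Let $P$ be a smooth variety with an admissible relation. It carries a
possibly singular foliation ${\cal F}$ with algebraic leaves and the
following two properties. A general leaf lies in a class. For very
general $a$, every irreducible subvariety through $a$ which lies in a
class is contained in the closure of the leaf of $a$.

We recall the reason. The irreducible subvarieties lying in a class form
countably many families. Take a covering family whose members have the
largest dimension. Suppose the members of some covering family through
the general points of one of them were not contained in it. They would
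then sweep out a larger irreducible subvariety in the same class, which
is impossible. Thus the chosen family defines ${\cal F}$. A very general
point avoids the families which do not cover $P$.

Suppose now that $P$ is an abelian scheme and that multiplication by $k$
preserves the relation. It is finite \'etale and sends a very general
leaf into a leaf. Hence
\begin{equation}\label{inv}
 {\cal F}=[k]^*{\cal F}.
\end{equation}
On an abelian variety, a foliation satisfying (\ref{inv}) is invariant
under translation by the $k$-power torsion points, which are dense. If
its leaves are algebraic, they are therefore the cosets of an abelian
subvariety.

By (\ref{mult}) this applies to $G_v/T_v$. We obtain a connected
algebraic subgroup $K_v\subset G_v$ containing $T_v$, with Lie algebra
$\Lk_v$. The function $c_v$ is constant on general cosets of $K_v$, and
so on all of them by admissibility. Moreover $K_v$ is the largest
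connected algebraic subgroup with this property.

Let $\Pi_v\subset\Lg_v/\Lk_v$ be the group of translations which
preserve $c_v$. It contains the image of $p_v$ by (\ref{periodic}).
It is countable. Indeed, its image in $G_v/K_v$ is a countable union of
closed sets. The translates of an irreducible one lie in classes, so it
is a point. We put
$$
 W_v=\{\,w\circ p_v \mid w\in(\Lg_v/\Lk_v)^*\}\subset\Hom(\Lambda,\C).
$$
This space has dimension $r_v=g-\dim K_v$, and its elements are
invariant under the monodromy at $v$.

For $v\in E$ the number $r_v$ is a constant $r$. To see this, let
$A_v\subset G_v/T_v$ be an abelian subvariety complementary to
$K_v/T_v$. It has dimension $r_v$, and by (\ref{surj}) it meets every
class in $X_b$. Let $P$ be a quotient, as in Step 2, of the restriction
of $G$ to a point or a curve mapping to $E$. Some irreducible closed set
of equivalent pairs in $P\times A_v$ dominates $P$. Its fibres over
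$A_v$ lie in classes and have dimension at least $\dim P-r_v$. So
\begin{equation}\label{codim}
 \mbox{the foliation on } P \mbox{ has codimension at most } r_v .
\end{equation}
With $P=G_{v'}/T_{v'}$ this reads $r_{v'}\le r_v$ for all $v,v'\in E$.

\head{Step 5}
Let $v\in E$, let $v'$ be another point of the polydisc of Step 3, and
let $I$ be the straight segment from $v$ to $v'$. It lies on an
algebraic curve. The toric rank is constant on $I\setminus\{v\}$. Fixing
the arguments of the $z_j$, we identify the lattices $\Lambda$ along $I$.
For $x\in I\setminus\{v\}$ we have
\begin{equation}\label{px}
 p_x(y)=h_y(x)+\sum_{z_j(v')\ne0}\frac{\log z_j(x)}{2\pi i}\,(N_jy)(x)
 \pmod{\Lt_x}.
\end{equation}

\begin{lem}\label{family}
 There are a smooth curve $C\to Z$, a lift of $I$ to $C$, and a smooth
 subgroup scheme $K'\subset G_C$ with connected fibres, such that:
 \begin{enumerate}
  \item $K'_x\subset K_x$ for all $x\in C$, with equality for uncountably
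        many $x\in I$, and $T_x\subset K'_x$ for $x\in I\setminus\{v\}$;
  \item every element of $W_v$ is the limit of $w(x)\circ p_x$ as
        $x\to v$ along $I$, for a holomorphic section $w$ of the
        annihilator of ${\rm Lie}\,K'$.
 \end{enumerate}
\end{lem}

\noindent{\sc Proof. \quad}
The abelian subvarieties of the fibres of an abelian scheme are
parametrized by countably many schemes, each finite and unramified over
the base. Hence uncountably many of the $K_x$ with $x\in I$ are fibres of
one subgroup scheme, defined over an open set of a finite cover $C$ of
our curve. One of the finitely many lifts of $I$ contains uncountably
many of these points. The closure of this subgroup scheme in $G_C$ is
flat, hence smooth. Let $K'$ be its fibrewise identity component.

The pairs $(a,a+a')$ with $a\in G_x$ and $a'\in K'_x$ form an irreducible
variety over $C$. Uncountably many of its fibres consist of equivalent
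pairs. By admissibility all of them do, and the first assertion follows.

Extend $w\in(\Lg_v/\Lk_v)^*$ to a section of the annihilator of
${\rm Lie}\,K'$. The holomorphic functions $w(x)((N_jy)(x))$ vanish at
$v$, because $\Lt_v\subset\Lk_v$. So the logarithmic terms of (\ref{px})
contribute zero in the limit. \qed

\head{Step 6}
We show that $W_v$ is locally constant along $E$. Take $v'\in E$ in
Step 5. Then $C$ maps into $E$. Since $r$ is constant, $K'_x=K_x$ for
all $x\in C$.

Over a dense open set of $C$, the quotient $P=G_C/K'$ is an abelian
scheme of relative dimension $r$. Its foliation ${\cal F}$ has rank at
least one by (\ref{codim}). No fibre $P_x$ is covered by curves lying in
classes. Hence ${\cal F}$ has rank one and is generically transverse to
the fibres. By (\ref{inv}), the closed set where ${\cal F}$ is singular
or not transverse is stable under $[k]^{-1}$. So it is a union of fibres,
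which we remove.

Fix a remaining point $x_1$. For $x$ near $x_1$, the flow along
${\cal F}$ gives isomorphisms of varieties $\theta_x:P_x\to P_{x_1}$,
holomorphic in $x$. They preserve $c$ at general points of $P$, and hence
everywhere by admissibility. So the linear part $d\theta_x$ sends $\Pi_x$
to $\Pi_{x_1}$. For each $y\in\Lambda$, the holomorphic function
$d\theta_x(p_x(y))$ takes its values in the countable group $\Pi_{x_1}$.
It is therefore constant, and so $W_x$ is constant near $x_1$.

The space $W_x$ depends analytically on $x\in I\setminus\{v\}$. Thus it
equals $W_{v'}$ there. Lemma \ref{family} gives $W_v\subset W_{v'}$, and
both have dimension $r$.

As $\nu$ is proper, we conclude that, after shrinking $U$, the spaces
$W_v$ with $v\in E$ extend to a local subsystem $W$ of $\nu^*R^1f_*\C$ on
$\nu^{-1}(U^\circ)$.

\head{Step 7}
We now use the assumption on $K_X$.

\begin{lem}\label{inertia}
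 Let $F\subset X$ be a prime divisor of multiplicity $m$ over a prime
 divisor $\Delta\subset B$. Let $D'$ be a component of $D$ which maps onto
 $\Delta$, and $\gamma$ the monodromy around $\Delta$. For all $x$ in a
 dense Zariski open subset of $D'$, every element of $W_x$ is fixed by
 $\gamma^m$.
\end{lem}

\noindent{\sc Proof. \quad}
Choose a rational map $B\dashrightarrow{\mathbb A}^{\dim B-1}$ which is
generically \'etale on $\Delta$, and let $S$ be its fibre through
$\nu(x)$. As $x$ is general, the curve $S$ is transverse to $\Delta$, the
variety $X_S$ is klt, and $lK_{X_S}$ has a generator $\Omega$ near the
fibre over $\nu(x)$.

Let $S_1\subset X_S$ be a curve transverse to $F$ at a general point of
that fibre. Take coordinates $(s,q_1,\dots,q_g)$ there such that
$S_1=\{q=0\}$ and $s^m$ is a coordinate on $S$. Choose a Galois cover
$(C,0)\to S_1$ such that $C\to S$ lifts to $(C,0)\to(Z,x)$. We write
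$s=u^d$ on $C$. The inertia group at $0$ is generated by
$\sigma:u\mapsto\zeta u$, where $\zeta=e^{2\pi i/d}$.

The element $\sigma$ acts on $G_C$, compatibly with the group law.
Using $S_1$ as the origin, we get a $\sigma$-invariant rational map
$\psi:G_C\dashrightarrow X_S$. By Lemma \ref{shift}, the restriction of
$[\psi]$ to $G_x$ is a translate of $c_x$. Continuing a period from $u$
to $\zeta u$ shows that $p_x(y)=\sigma p_x(\gamma^my)$. It is therefore
enough to prove
\begin{equation}\label{goal}
 (\sigma-1)G_x\subset K_x .
\end{equation}

Choose a basis $\eta_1,\dots,\eta_g$ of invariant relative one forms on
$G_C$ near $0$, with $\sigma^*\eta_j=\zeta^{a_j}\eta_j$ and $0\le a_j<d$.
Then
$$
 \psi^*\Omega=\phi(u)\,(\eta_1\wedge\dots\wedge\eta_g\wedge du)^l
$$
for a meromorphic function $\phi$. Since $X_S$ is klt and $\psi$ is
generically finite, ${\rm ord}\,\phi>-l$.

The normalization of $X_S\times_SC$ is smooth over $C$ along the chosen
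origin, with coordinates $(u,q)$. By the N\'eron property, the $\eta_j$
are holomorphic in these coordinates. As $\sigma$ acts only on $u$, the
form $\eta_j$ is divisible by $u^{a_j}$. On the other hand $\Omega$ is a
unit times $(u^{d-1}dq_1\wedge\dots\wedge dq_g\wedge du)^l$. Comparing
orders, we find ${\rm ord}\,\phi\le l(d-1-\sum a_j)$. Hence
\begin{equation}\label{age}
 \sum_j a_j/d<1 .
\end{equation}

Put $A_0=G_x/T_x$. The general fibres of $G_x/\sigma\to A_0/\sigma$ are
unirational. By \cite{ghs}, smooth projective models of these two
varieties have the same maximal rationally connected quotient $R$, and
$R$ is not uniruled. Multiplication by $k$ acts on $A_0/\sigma$ and
preserves this quotient. So the foliation defined by
$A_0\dashrightarrow R$ satisfies (\ref{inv}), and its leaves are the
cosets of a $\sigma$-stable abelian subvariety $A_1$.

The map $\psi$ is defined at the generic point of the divisor
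$G_x\subset G_C$, and its restriction factors through $G_x/\sigma$.
Hence $[\psi]$ is constant on very general cosets of $A_1$, which gives
$A_1\subset K_x/T_x$.

The variety $(A_0/A_1)/\sigma$ is generically finite over $R$, so it is
not uniruled. By \cite[Theorem 2]{kl}, a quotient of an abelian variety
by a finite group is uniruled if some element has a fixed point with
eigenvalues $e^{2\pi i\rho_j}$, where $0\le\rho_j<1$ and
$0<\sum\rho_j<1$. Now $\sigma$ fixes the origin of $A_0/A_1$, and its
eigenvalues there are among the $\zeta^{a_j}$. By (\ref{age}) it acts
trivially on $A_0/A_1$. This proves (\ref{goal}). \qed

\medskip
We deduce that $\pi$ fixes every element of every stalk of $W$. Let
$\gamma^m$ be a meridian, and lift its tail to $\nu^{-1}(U^\circ)$. The
lift ends near an irreducible component $D'$ of $D\cap\nu^{-1}(U)$ which
maps onto a divisor through $b$. Since $\nu$ is proper, $D'$ contains a
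point $v\in E$.

Because $W$ is a local system, we may slide the loop along a dense open
part of $D'$. So we may assume that it lies near a segment $I\subset D'$
issuing from $v$, and that Lemma \ref{inertia} applies on
$I\setminus\{v\}$. Write an element of $W_v$ as the limit of
$w(x)\circ p_x$, as in Lemma \ref{family}. For uncountably many $x\in I$
this functional lies in $W_x$, and so is fixed by $\gamma^m$. By
analyticity it is fixed for all $x\in I\setminus\{v\}$, and so is its
limit. The claim now follows from $(*)$.

\head{Step 8}
Fix $v\in E$ and a smooth curve $(C,0)\to(Z,v)$ which does not map into
$D$. Consider the specialization map
$$
 {\rm sp}:H^1(X_b,\C)=H^1(X_U,\C)\longrightarrow\Hom(\Lambda,\C).
$$
It is injective by (\ref{onto}). Its image is the space of
$\pi$-invariants. This is the local invariant cycle theorem
\cite[6.2.9]{bbd}, applied to a resolution of $X$. Passing to the
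resolution does not change $H^1(X_U,\C)$, since $X$ has rational
singularities.

The map ${\rm sp}$ is a morphism to the limit mixed Hodge structure along
$C$ \cite[Chapter 11]{ps}. The limit $F^1$ consists of the functionals
$y\mapsto w(y_0)$ with $w\in\Lg_v^*$. Here $y_0$ is the constant term of
the period $y$ along $C$, and $y_0\equiv p_v(y)$ modulo $\Lt_v$. Thus
$W_v$ lies in the limit $F^1$. By Step 7 and strictness,
\begin{equation}\label{incl}
 W_v\subset{\rm sp}\,(F^1H^1(X_b)).
\end{equation}

The map $\varphi:G_C\dashrightarrow X$ restricts to a rational map
$G_v\dashrightarrow X_b$. Resolve it on a smooth compactification of
$G_v$, whose Albanese variety is $G_v/T_v$. A class
$\alpha\in F^1H^1(X_b)$ then pulls back to an invariant one form
$w_\alpha\in(\Lg_v/\Lt_v)^*$. By functoriality,
\begin{equation}\label{aj}
 \AJ(c_v(0),c_v(\xi))=\bigl(\alpha\mapsto w_\alpha(\xi)\bigr)
 \quad\mbox{in } J(X_b).
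\end{equation}
The left side is zero for $\xi\in\Lk_v$. As $H_1(X_b,\Z)$ is countable,
$w_\alpha$ vanishes on $\Lk_v$.

Write ${\rm sp}(\alpha)(y)=w(y_0)$. A loop in $G_v$ which avoids the
indeterminacy locus of $\varphi$ can be pushed into a nearby fibre of
$G_C$. Hence $w$ and $w_\alpha$ agree on $H_1(G_v,\Z)$. This lattice
spans $\Lg_v$ over $\C$, so $w=w_\alpha$ and
$$
 {\rm sp}(\alpha)=w_\alpha\circ p_v\in W_v .
$$
Together with (\ref{incl}), this shows that $\alpha\mapsto w_\alpha$ is
an isomorphism of $F^1H^1(X_b)$ onto $(\Lg_v/\Lk_v)^*$. By (\ref{onto}),
its transpose carries the image of $p_v$ onto the image of $H_1(X_b,\Z)$.
Therefore
$$
 J(X_b)=(\Lg_v/\Lk_v)/p_v(\Lambda).
$$
By (\ref{periodic}) and (\ref{surj}), $c_v$ induces a surjection from
this group onto the set of classes in $X_b$. By (\ref{aj}), the map
$\AJ(c_v(0),\,\cdot\,)$ is a left inverse of it. So both maps are
bijective, and Abel's theorem holds for $X_b$. \qed

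\head{Proof of Corollary 1}
By purity of the branch locus, $X'\to X$ is \'etale. So $X'_{b'}$ is a
connected finite covering of $X_b$ and has finite fundamental group.
Hence $J(X'_{b'})=0$, and $X'_{b'}$ is rationally chain connected. The
same holds for its image $X_b$. \qed

\head{Proof of Corollary 2}
The general fibre is an abelian variety and $f$ is equidimensional
\cite{m1,m2}. The base is ${\mathbb P}^n$ \cite{openai,liu}, and there is
no multiple fibre in codimension one \cite{kos,kv}. So the theorem
applies with $B'=B$.

Let $Y$ be a resolution of a component of $X_b$. The image of
$H^1(X_b,{\mathbb Q})$ in $H^1(Y,{\mathbb Q})$ is a Hodge substructure. It
defines a morphism from $Y$ to an abelian variety of dimension at most
$q$. The map $\AJ$ of $X_b$ vanishes on pairs of points in one connected
component of a fibre of this morphism. By Abel's theorem, a general point
of each component of $X_b$ thus lies on a subvariety of dimension $n-q$
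which is contained in one class. Taking limits of these subvarieties and
using admissibility, we get the same for every point. \qed

\end{document}
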